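\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fG}{\mathfrak G}
\newcommand{\tv}{\tilde v}

\title[Viscous shock waves with rough perturbations]{Stability of Viscous Shock Waves of the Compressible Navier--Stokes System with Rough Initial Perturbations of Finite or Infinite Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
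We prove that every viscous shock wave of the one-dimensional isentropic Navier--Stokes equations with constant viscosity attracts, up to a shift, all weak solutions whose initial relative energy is finite. The shock and the perturbation may both be arbitrarily large, and the data need neither derivatives nor pointwise bounds. The velocity converges uniformly, and so does the specific volume if it is initially bounded above. We also treat perturbations of infinite energy. If the initial relative energy is uniformly locally bounded and has mean value zero on the line, the solution converges locally uniformly around the shock, along a set of times of density one. This covers data which tend to the end states with no rate at all. The proof combines a variational relative entropy of Mei and Yuan with a majorant of the pressure built from the history of the stress, and with cutoffs whose speeds depend on the solution.
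\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The model}
In Lagrangian coordinates, a one-dimensional viscous isentropic gas obeys
\begin{equation}\label{ns}
v_t-u_x=0,\qquad u_t+p(v)_x=\Big(\frac{\mu u_x}{v}\Big)_x,\qquad (v,u)|_{t=0}=(v_0,u_0),
\end{equation}
for $t>0$ and $x\in\R$. Here $v>0$ is the specific volume, $u$ is the velocity, $p(v)=v^{-\gamma}$ with $\gamma>1$, and $\mu>0$ is a constant.

Fix two states joined by a 2-shock. With $p_\pm=p(v_\pm)$, this means
\begin{equation}\label{rh}
0<v_-<v_+,\qquad s=\sqrt{\frac{p_--p_+}{v_+-v_-}},\qquad u_+-u_-=-s(v_+-v_-).
\end{equation}
The viscous shock wave is the traveling wave $(V,U)(x-st)$ of \eqref{ns} with limits $(v_\pm,u_\pm)$ at $\pm\infty$, normalized by $V(0)=(v_-+v_+)/2$. Shocks of the first family reduce to this case by $(x,u)\mapsto(-x,-u)$.

Perturbations are measured by the relative energy. Set $Q(v)=v^{1-\gamma}/(\gamma-1)$ and
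\[
Q(v|\bar v)=Q(v)-Q(\bar v)+p(\bar v)(v-\bar v),\qquad
\eta(v,u|\bar v,\bar u)=\tfrac12(u-\bar u)^2+Q(v|\bar v).
\]
We write $\eta_*=\eta(v,u|v_\pm,u_\pm)$ for $\pm x>0$, and $\eta_0$ for the same quantity formed with $(v_0,u_0)$.

\subsection{The main results}
We work with solutions whose energy is uniformly locally finite.

\begin{definition}\label{def}
A \emph{weak solution} is a distributional solution of \eqref{ns} with the following properties.
\begin{enumerate}
\item[(a)] $0<v\in C([0,\infty);L^1_\loc)$, $u$ is weakly continuous in time with values in $L^2_\loc$, and the initial data are attained strongly in these spaces.
\item[(b)] $u_x,\,p(v)\in L^1_\loc([0,\infty)\times\R)$, and for each $T<\infty$
\begin{equation}\label{class}
\sup_{y\in\R}\Big(\sup_{0\le t\le T}\int_y^{y+1}\eta_*\,dx+\int_0^T\!\!\int_y^{y+1}\frac{u_x^2}{v}\,dx\,dt\Big)<\infty .
\end{equation}
\end{enumerate}
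\end{definition}

Given a shift $X(t)$, let $(V^X,U^X)(t,x)=(V,U)(x-st-X(t))$ and
\[
\mathsf d^X(t,x)=|u-U^X|(t,x)+\frac{|v-V^X|(t,x)}{1+v_0(x)} .
\]

\begin{theorem}\label{main}
Let $\gamma>1$, $\mu>0$, and let the end states satisfy \eqref{rh}, with no restriction on $v_+-v_-$. Let $v_0>0$ and $u_0$ be measurable functions such that
\begin{equation}\label{uloc}
\sup_{y\in\R}\int_y^{y+1}\eta_0\,dx<\infty .
\end{equation}
Then \eqref{ns} has a weak solution, and every weak solution has the following properties.
\begin{enumerate}
\item[(i)] \emph{Finite energy.} If $\int_\R\eta_0\,dx<\infty$, there is a Lipschitz shift $X$ such that
\begin{equation}\label{conv1}
\lim_{t\to\infty}\|\mathsf d^X(t)\|_{L^\infty(\R)}=0,\qquad \lim_{t\to\infty}\dot X(t)=0,\qquad
\sup_{t\ge0}\int_\R\eta(v,u|V^X,U^X)\,dx<\infty .
\end{equation}
Moreover, with a constant $C$ independent of $t$ and $x$,
\begin{equation}\label{vbound}
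C^{-1}\min\{1,\,v_0(x)+t^{1/\gamma}\}\le v(t,x)\le C\big(1+v_0(x)e^{-t/C}\big).
\end{equation}
\item[(ii)] \emph{Infinite energy.} Suppose only that
\begin{equation}\label{sub}
\lim_{R\to\infty}\frac1R\int_{-R}^R\eta_0\,dx=0 .
\end{equation}
Then there are a measurable shift $X(t)=o(t)$ and a set $\fG\subset(0,\infty)$ with $|\fG\cap[0,T]|/T\to1$ as $T\to\infty$ such that, for every $L>0$,
\begin{equation}\label{conv2}
\lim_{\fG\ni t\to\infty}\|\mathsf d^X(t)\|_{L^\infty(|x-st-X(t)|\le L)}=0 .
\end{equation}
In addition, with no exceptional times,
\begin{equation}\label{conv3}
\lim_{t\to\infty}\frac1t\int_{-Lt}^{Lt}|v(t,x)-V(x-st)|\,dx=0 .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
Zhang and Zhao \cite[Theorem 1.1]{ZZ} assume that the perturbation lies in $H^1$, that $\inf v_0>0$, and that $v_+-v_-$ is below a threshold depending on the data. Their strong solutions are weak solutions in the above sense, and their $v_0$ is bounded. Thus part (i) contains their conclusions, and it requires none of these three assumptions.

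Part (ii) also drops square integrability. It applies, for example, to all bounded measurable data with $\inf v_0>0$ that tend to $(v_\pm,u_\pm)$ as $x\to\pm\infty$.
\end{remark}

\begin{remark}
The factor $1+v_0$ in $\mathsf d^X$ is needed: by \eqref{rep} below, $v(t)$ is unbounded for all $t$ if $v_0$ is unbounded. In \eqref{sub} the value zero cannot be replaced by a small positive number, as a shock with slightly different end states shows.

The convergence \eqref{conv2} need not hold on the whole line. Indeed, take $(v_0,u_0)=(v_+,u_++1)$ on the intervals $[2^n,2^n+n]$ and $(v_0,u_0)=(V,U)$ elsewhere. By \eqref{holder} and \eqref{lei}, the energy relative to $(v_+,u_++1)$ on the $n$th interval is bounded in $n$ at each fixed time. Hence $u(t,x)$ does not tend to $u_+$ as $x\to\infty$.

We do not know whether exceptional times really occur in \eqref{conv2}. Uniqueness of weak solutions is neither used nor claimed.
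\end{remark}

\subsection{Former related results and main ideas}
The energy method for viscous shocks goes back to Matsumura--Nishihara \cite{MN} and Goodman \cite{Go}, who considered small perturbations of zero mass. For strong shocks and small perturbations, Mascia--Zumbrun \cite{MZ} deduced nonlinear stability from spectral stability, and Vasseur--Yao \cite{VY} and He--Huang \cite{HH} gave energy proofs based on the effective velocity. The method of $a$-contraction with shifts of Kang--Vasseur \cite{KV}, used for large time behavior in \cite{KVW}, treats weak shocks with no condition on the mass. Large perturbations of weak shocks of \eqref{ns} were studied in \cite{WZZ} and \cite{ZZ}. Periodic and quasiperiodic perturbations were studied by Huang--Yuan \cite{HY} and Chang--Zhao \cite{CZ}, under conditions of small amplitude or high frequency.

Two recent papers are closest to this one. Wu and Yuan \cite{WY} treat shocks of \eqref{ns} of any strength, for $H^1$ perturbations of small relative energy. Mei and Yuan \cite{MY} treat shocks of any strength and large perturbations, for viscosities proportional to $v^{-\beta}$ with $0<\beta\le\gamma$, a range which excludes constant viscosity. They assume that $v$ and $1/v$ are bounded and that the effective relative entropy, which involves $v_x$, is finite. Both papers also prove decay in $L^2$, and \cite{WY} determines the shift asymptotically. We do not address those two questions.

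Our starting point is the main idea of \cite{MY}. One weights the relative entropy by the reciprocal of the reference pressure and minimizes it over all monotone reference profiles, with a logarithmic penalty for deforming the shock. The entropy is formed with the effective velocity $u-\mu v_x/v$, as in the estimates of Kanel' \cite{Ka} and Bresch--Desjardins \cite{BD}. For our data this functional is infinite, for two separate reasons.

First, $v_x$ does not exist, and the equations do not smooth $v$; compare Hoff \cite{Ho}. We therefore split the representation formula of Kazhikhov--Shelukhin \cite{KS} into the part coming from $v_0$ and the part generated by the stress. The second part defines a function $\pi\ge p(v)$ which belongs to $H^1_\loc$ for $t>0$. The effective velocity formed with $\pi$ satisfies $h_t+\pi_x=0$ exactly. Once the internal energy is replaced by $v\pi/(\gamma-1)$, every error caused by the roughness of $v$ has a favorable sign (Lemma \ref{lem-id}).

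Second, the total energy may be infinite, and no bound on the sound speed is available to localize it. We use cutoffs which move at a speed set by the local maximum of $\pi$. The distance they travel is controlled by the energy they remove and by the dissipation at a larger scale. The estimate then closes by induction from large scales to small ones (Proposition \ref{prop-sub}).

\subsection{Outline of this paper and notations}
Section 2 contains the basic properties of weak solutions and the constructions just described. Section 3 proves existence and the a priori estimates. Theorem \ref{main} is completed in Section 4.

\smallskip
\noindent\textit{Notations.} A \emph{cell} is an interval of length one. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $\gamma$ and the end states, and $C(N)$ may also depend on $N$. We write $A\sim B$ if $cB\le A\le CB$. The step function $S_z$ equals $v_\pm$ for $\pm(x-z)>0$, and
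\[
E(t,z)=\int_{-\infty}^z\eta(v,u|v_-,u_-)\,dx+\int_z^\infty\eta(v,u|v_+,u_+)\,dx,\qquad D(t)=\int_\R\frac{u_x^2}v\,dx .
\]
Rescaling $(t,x)$ and adding a constant to $u$, we assume from now on that
\[
\mu=1,\qquad su_\pm=p_\pm .
\]

\section{Preliminary}

\subsection{Properties of the viscous shock wave}
Put $k=u_-+sv_-=u_++sv_+$ and
\[
g(v)=k-sv-p(v)/s .
\]
Since $g''<0$ and $g(v_\pm)=0$, we have $g(v)\sim(v-v_-)(v_+-v)$ on $[v_-,v_+]$. One integration of the traveling wave equations gives
\begin{equation}\label{profile}
U=k-sV,\qquad V'=Vg(V).
\end{equation}
So $V$ is strictly increasing and tends to $v_\pm$ exponentially.

For $\bar v\in[v_-,v_+]$ and $\bar u\in[u_+,u_-]$, the quantity $\eta=\eta(v,u|\bar v,\bar u)$ satisfies the elementary bounds
\begin{equation}\label{elem}
\begin{gathered}
|\ln(v/\bar v)|^2\le CQ(v|\bar v),\qquad |v-\bar v|\le C\big(Q(v|\bar v)^{1/2}+Q(v|\bar v)\big),\\
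1+\eta\sim v+\eta\sim1+u^2+v+Q(v).
\end{gathered}
\end{equation}

\subsection{Useful identities and inequalities}
For a weak solution define the stress and its time integral by
\[
\sigma=p(v)-\frac{u_x}v,\qquad \Theta(t,x)=\int_0^t\sigma(\tau,x)\,d\tau,
\]
and put $\alpha=(\gamma-1)/(4\gamma)$.

\begin{lemma}\label{lem-rep}
The function $\Theta$ is continuous, $\Theta_x=u_0-u$, and for almost every $x$
\begin{equation}\label{rep}
v^\gamma e^{\gamma\Theta}=v_0^\gamma+\gamma\int_0^te^{\gamma\Theta}\,d\tau .
\end{equation}
Let $I$ be a cell and $0<\tau\le1$. If $\sup_{[t_1,t_1+\tau]}\int_I\eta_*\,dx+\int_{t_1}^{t_1+\tau}\!\int_Iu_x^2/v\,dx\,dt\le N$, then
\begin{equation}\label{holder}
\int_{t_1}^{t_1+\tau}\big(\|p(v)\|_{L^2(I)}+\|\sigma\|_{L^2(I)}\big)dt\le C(N)\tau^{2\alpha},\qquad
\sup_I|\Theta(t_1+\tau)-\Theta(t_1)|\le C(N)\tau^\alpha .
\end{equation}
In particular, $\Theta$ is bounded on each strip $[0,T]\times\R$.
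\end{lemma}

\begin{proof}
Integrating $u_t+\sigma_x=0$ gives $\Theta_x=u_0-u$. Thus $\Theta\in C_tL^1_\loc\cap L^\infty_tH^1_\loc$ on finite time intervals, so $\Theta$ is continuous. For almost every $x$ we have $v_t=(p(v)-\sigma)v$ with a locally integrable coefficient. Hence $v(\cdot,x)$ stays positive and $(v^\gamma)_t+\gamma\sigma v^\gamma=\gamma$, which gives \eqref{rep}.

The same formula holds from any starting time, so take $t_1=0$. In the rest of this proof constants depend on $N$. The oscillation of $\Theta(t)$ on $I$ is at most $C$. For each $t\le\tau$, Chebyshev's inequality gives points of $I$ at which both $v_0$ and $v(t)$ lie in $[c,C]$. Using \eqref{rep} at such a point, we obtain for every $x\in I$
\[
c\le e^{\gamma\Theta(t,x)}\le C+C\int_0^te^{\gamma\Theta(t',x)}\,dt' .
\]
Gronwall's inequality gives $|\Theta|\le C$, and then \eqref{rep} gives $1/v\le Ct^{-1/\gamma}$. Since $p(v)^2=(\gamma-1)v^{-\gamma-1}Q(v)$,
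\[
\|p(v)\|_{L^2(I)}+\|u_x/v\|_{L^2(I)}\le Ct^{-\frac{\gamma+1}{2\gamma}}+Ct^{-\frac1{2\gamma}}\Big(\int_I\frac{u_x^2}v\,dx\Big)^{1/2}.
\]
Integration proves the first bound in \eqref{holder}. The second follows from $\|\Theta\|_{L^\infty(I)}^2\le C\|\Theta\|_{L^2(I)}\|\Theta\|_{H^1(I)}$.
\end{proof}

\begin{lemma}\label{lem-chain}
We have $u\in C([0,\infty);L^2_\loc)$ and $Q(v)\in C([0,\infty);L^1_\loc)$. Let $f=u-\bar u$, where $\bar u$ is bounded and $\bar u_t,\ \bar u_x/\sqrt v\in L^2_\loc$. If $F(f)=f^2/2$ or $F(f)=(\pm f-\kappa)_+^2/2$, then for $t>0$
\begin{equation}\label{chain}
F(f)_t+\big(\sigma F'(f)\big)_x=\sigma F''(f)f_x-\bar u_tF'(f).
\end{equation}
\end{lemma}

\begin{proof}
The continuity of $Q(v)$ follows from \eqref{rep} and dominated convergence. On a strip $[t_1,T]\times\R$ with $t_1>0$, formula \eqref{rep} shows that $v$ is comparable to the time-independent weight $1+v_0$. Also $v\sigma^2\le2v^{1-2\gamma}+2u_x^2/v$. Hence $\sigma\sqrt{1+v_0}$ and $f_x/\sqrt{1+v_0}$ belong to $L^2_\loc$ on this strip.

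Mollify $f_t+\sigma_x=-\bar u_t$ in time. The mollified functions satisfy \eqref{chain} for smooth $F$ with bounded $F''$. They converge in the two weighted spaces, so the identity passes to the limit. The truncated squares follow by approximating $F$. The identity for the difference of two mollifications of $u$ shows that they form a Cauchy family in $C_tL^2_\loc$, locally in $t>0$. Continuity at $t=0$ is part of the definition.
\end{proof}

In particular, a weak solution may be restarted at any time.

Now fix a constant state $(\bar v,\bar u)$ and a time $T$. Put $\bar p=p(\bar v)$, $\eta=\eta(v,u|\bar v,\bar u)$ and
\[
\omega(x)=\eta(0,x)+\int_0^T\frac{u_x^2}v\,dt,\qquad
\Phi(I)=\operatorname*{ess\,inf}_{x\in I}\int_0^T|\sigma-\bar p|\,|u-\bar u|\,dt .
\]
Lemma \ref{lem-chain} gives $\eta_t+((\sigma-\bar p)(u-\bar u))_x+u_x^2/v=0$. Let $J$ be the interval between two disjoint cells $I_1$ and $I_2$. We test this identity with a Lipschitz cutoff whose derivative is supported where the two infima are almost attained. The result is
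\begin{equation}\label{lei}
\int_J\eta(t)\,dx+\int_0^t\!\!\int_J\frac{u_x^2}v\,dx\,d\tau\le\int_{I_1\cup J\cup I_2}\eta(0)\,dx+\Phi(I_1)+\Phi(I_2),\qquad 0\le t\le T .
\end{equation}
For a given solution and a given $T$, the fluxes $\Phi(I)$ are bounded uniformly in $I$, by \eqref{class} and \eqref{holder}. The next lemma bounds them in terms of $\omega$ alone.

\begin{lemma}\label{lem-flux}
Let $(\bar v,\bar u)$ be one of the end states. There is $c_0>0$ for which the following hold.
\begin{enumerate}
\item[(a)] Let $T\ge1$. For almost every $x$ with $T\omega(x)\le c_0$,
\[
\sup_{t\le T}|\Theta(t,x)-\bar pt|^2\le T\int_0^T|\sigma-\bar p|^2\,dt\le CT^3\omega(x).
\]
If $I$ is a cell and $4T\int_I\omega\le c_0$, then $\Phi(I)\le CT^3\int_I\omega$.
\item[(b)] For each $N$ there is $\tau(N)\in(0,1]$ such that $\Phi(I)\le C(N)$ whenever $T\le\tau(N)$ and $\int_I\omega\le N$.
\end{enumerate}
\end{lemma}

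\begin{proof}
Since $(\sqrt v)_t=u_x/(2\sqrt v)$,
\begin{equation}\label{sqrt}
|\sqrt{v(t,x)}-\sqrt{v_0(x)}|\le\tfrac12\sqrt{T\omega(x)}\qquad(t\le T).
\end{equation}
If $T\ge1$ and $T\omega(x)\le c_0$, this gives $|v-\bar v|\le C\sqrt{T\omega(x)}\le\bar v/2$. The first claim of (a) follows.

Put $\delta=\int_I\omega$ and $I'=\{x\in I:\omega(x)\le4\delta\}$, so that $|I'|\ge3/4$. By \eqref{sqrt} we have $\int_Iv\le C$. Hence the oscillation of $u(t)$ on $I$ is at most $C(\int_Iu_x^2/v)^{1/2}$. Choose $x_1,x_2\in I'$ with $x_2-x_1\ge1/2$. From $\Theta_x=u_0-u$ and the first claim,
\[
\Big|\int_{x_1}^{x_2}(u-\bar u)\,dx\Big|^2\le CT^3\delta .
\]
Thus $\int_0^T\|u-\bar u\|_{L^\infty(I)}^2\,dt\le CT^4\delta$. The Cauchy--Schwarz inequality at the points of $I'$ gives $\Phi(I)\le CT^3\delta$.

In case (b), $v_0$ is bounded above and below on $I'$ in terms of $N$. By \eqref{sqrt}, so is $v(t)$ if $\tau(N)$ is small. Then $\int_0^T|\sigma-\bar p|^2dt\le C(N)$ on $I'$, and the same argument applies.
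\end{proof}

\subsection{Construction of the pressure majorant}
For $t>0$ define
\begin{equation}\label{pi}
\pi=\frac{e^{\gamma\Theta}}{\gamma\int_0^te^{\gamma\Theta}d\tau},\qquad
\tv=\pi^{-1/\gamma},\qquad
h=\frac{\int_0^te^{\gamma\Theta}u\,d\tau}{\int_0^te^{\gamma\Theta}d\tau},\qquad b=u-h .
\end{equation}
On each strip $[t_0,T]\times\R$ with $t_0>0$, the function $\pi$ is continuous and lies between two positive constants, and $h\in L^\infty_tL^2_\loc$. Differentiation gives
\begin{equation}\label{pieq}
\pi_t=\gamma\pi(\sigma-\pi),\qquad h_t=\gamma\pi b=-\pi_x,\qquad b=(\ln\tv)_x .
\end{equation}
Formula \eqref{rep} reads $v^\gamma=\tv^\gamma+(v_0e^{-\Theta})^\gamma$. Therefore
\begin{equation}\label{major}
0\le v-\tv\le v_0e^{-\Theta},\qquad 0\le v(\pi-p(v))\le\gamma\pi(v-\tv).
\end{equation}
By \eqref{pieq} and $v_t=u_x=v(p(v)-\sigma)$, the modified energy $\cE=\frac12h^2+\frac{v\pi}{\gamma-1}$ satisfies
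\begin{equation}\label{Et}
\cE_t=-h\pi_x-\pi u_x-\frac\gamma{\gamma-1}\,v\pi(\pi-p(v)).
\end{equation}
In particular, $\cE_t$, $h_t$ and $v_t$ are locally integrable for $t>0$.

\subsection{Construction of the weight function}
Let $W(x)$ be nondecreasing and absolutely continuous, with values in $[v_-,v_+]$. We associate with it
\[
r=p(W),\qquad a=\frac1r=W^\gamma,\qquad w=a\pi,\qquad q=\frac{W_x}W,
\]
and we abbreviate $g(W)$ to $g$. The function $a$ is the weight. The modified relative energy is
\begin{equation}\label{e}
\begin{aligned}
\mathsf e=\mathsf e(W)&=\frac12\Big(h-\frac rs\Big)^2+Q(v|W)+\frac{v(\pi-p(v))}{\gamma-1}\\
&=\frac12\Big(h-\frac rs\Big)^2+Q(\tv|W)+(v-\tv)\Big(\frac\pi{\gamma-1}+r\Big).
\end{aligned}
\end{equation}
All terms in both lines are nonnegative. Since $w=(W/\tv)^\gamma$, \eqref{elem} gives
\begin{equation}\label{ecoer}
|h-r/s|^2+|\ln w|^2+Q(v|W)\le C\mathsf e,\qquad |v-W|\le C(\mathsf e^{1/2}+\mathsf e).
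\end{equation}
Expanding \eqref{e}, we find
\begin{equation}\label{Gamma}
a\mathsf e=a\cE-\frac hs+v+\frac r{2s^2}-\frac{\gamma W}{\gamma-1},\qquad
\Gamma:=\frac{\partial(a\mathsf e)}{\partial a}=\cE-\frac{r^2}{2s^2}-Q(W).
\end{equation}

Next we define the cutoff. Fix $1\le t_0<T$, $\ell\ge1$ and $R\ge8\ell$. Let $K\ge1$ be a constant depending only on $\gamma$ and the end states, to be chosen in Lemma \ref{lem-diff}. By Peano's theorem there are $C^1$ curves $Y_1,Y_2,Y_3$ on $[t_0,T]$, starting at $-2R$, $R$ and $2R$ respectively, such that
\[
\dot Y_1=K(1+M_1),\qquad \dot Y_2=K(1+M_2),\qquad \dot Y_3=-K(1+M_3).
\]
Here $M_i(t)$ is the maximum of $\pi(t,\cdot)$ on the \emph{window} $I_i(t)=[Y_i(t),Y_i(t)+\ell]$. Fix a smooth nondecreasing $\zeta$ with $\zeta=0$ on $(-\infty,0]$, $\zeta=1$ on $[1,\infty)$ and $|\zeta''|^2\le C\zeta'$. Set
\[
\chi=\zeta\Big(\frac{x-Y_1}\ell\Big)+\zeta\Big(\frac{x-Y_2}\ell\Big)-2\zeta\Big(\frac{x-Y_3}\ell\Big).
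\]
We call $(R,\ell)$ \emph{admissible} on $[t_0,T]$ if
\begin{equation}\label{adm}
\Sigma(T):=\sum_{i=1}^3\int_{t_0}^T(1+M_i)\,dt\le\frac R{4K}.
\end{equation}
In that case each curve travels at most $R/4$, so the windows are disjoint. Moreover $0\le\chi\le2$, $\chi=1$ on $[-3R/2,Y_2]$, and
\begin{equation}\label{chi}
\chi\ge1\ \text{on }[-\tfrac32R,\tfrac32R],\qquad \operatorname{supp}\chi\subset[-2R,\tfrac{17}8R],\qquad
\chi_t=-K(1+M_i)|\chi_x|\ \text{on }I_i .
\end{equation}

\subsection{Construction of the profile and its position}
Let $(R,\ell)$ be admissible. Put $H(q,g)=q\ln(q/g)-q+g\ge0$, with $H(0,g)=g$. Adapting the functional of \cite{MY}, define
\[
\cF(t,W)=\int_\R\chi a\mathsf e\,dx+\frac1s\int_\R H(q,g)\,dx,\qquad \cJ(t)=\inf_W\cF(t,W).
\]
The infimum is taken over all $W$ as above with $W=v_-$ for $x\le-R$ and $W=v_+$ for $x\ge Y_2(t)$.

\begin{lemma}\label{lem-min}
The infimum is attained. For every minimizer, $q$ is positive and absolutely continuous on $[-R,Y_2(t)]$, and on this interval
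\begin{equation}\label{EL}
(q-g)_x=sa_x\Gamma .
\end{equation}
For a fixed solution and fixed parameters, $q$ is bounded uniformly in $t\in[t_0,T]$.
\end{lemma}

\begin{proof}
Take as unknown the function $q\ge0$ on $[-R,Y_2]$, subject to $\int q=\ln(v_+/v_-)$. The integral
\[
\int q\ln g\,dx=\int_{v_-}^{v_+}\frac{\ln g(\theta)}\theta\,d\theta
\]
is finite and does not depend on $q$. So, up to a constant, $s\cF$ is the sum of $\int q\ln q$ and a bounded, continuously differentiable functional of $W\in C([-R,Y_2])$. A minimizing sequence is therefore weakly precompact in $L^1$, and convexity of $q\ln q$ gives a minimizer $q$.

Compare $q$ with $q+\epsilon(q^*-q)$, use convexity, and let $\epsilon\downarrow0$. We find that $q$ also minimizes
\[
\int(q^*\ln q^*+q^*\Xi)\,dx,\qquad \Xi(x)=\int_x^{Y_2}\big(s\gamma a\Gamma+Wg'(W)\big)\,dx',
\]
among all $q^*\ge0$ with the same integral. Jensen's inequality forces $q$ to be a constant multiple of $e^{-\Xi}$. Differentiating and using $a_x=\gamma aq$ gives \eqref{EL}. The last claim holds because $\Xi$ is bounded on $[t_0,T]$.
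\end{proof}

From now on $W$ denotes a minimizer at the time considered. Its \emph{position} $z(t)\in[-R,5R/4]$ is defined by $W(z(t))=V(0)$. The inequality $H(q,g)\ge g/2-q\ln2$ gives
\begin{equation}\label{tight}
\int_\R|W-S_{z(t)}|\,dx\le C\int_\R g\,dx\le C(1+\cJ(t)).
\end{equation}

\section{Global existence and a priori estimates}

\subsection{Global existence}
We use the following classical theorem \cite{Ka,MV}. If $(v_0-v_+,u_0-u_+)\in H^1(\R)$ and $\inf v_0>0$, then \eqref{ns} has a global strong solution. On each finite time interval it satisfies $(v-v_+,u-u_+)\in L^\infty_tH^1$ and $u_x\in L^2_tH^1$, and $v$ lies between two positive constants.

\begin{proposition}\label{prop-ex}
Under \eqref{uloc}, problem \eqref{ns} has a weak solution.
\end{proposition}

\begin{proof}
In this proof $\eta$, $\omega$ and $\Phi$ refer to the state $(v_+,u_+)$. Replace the data by this state for $|x|\ge n$ and mollify at scale $1/n$. Let $(v^n,u^n)$ be the resulting strong solutions. By Jensen's inequality their initial energy on every cell is at most some $N\ge1$ independent of $n$.

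\emph{Step 1. Uniform bounds.} Let $\tau=\tau(30N)$ be given by Lemma \ref{lem-flux}(b). Suppose that at a time $t_1$
\begin{equation}\label{avg}
\int_J\eta^n(t_1)\,dx\le N|J|+B\qquad\text{for all $n$ and all intervals $J$}.
\end{equation}
This holds for $t_1=0$ with $B=N$. Form $\omega^n$ on $[t_1,t_1+\tau]$. We claim that $\int_J\omega^n\le10N|J|$ for every $J$ of integer length at least $R_*$, where $R_*$ depends only on $N$ and $B$.

For fixed $n$ this holds for all sufficiently long intervals, since $\omega^n\in L^1(\R)$. Suppose it holds for the interval $3J$ concentric with $J$. Then each outer third of $3J$ contains a cell $I$ with $\int_I\omega^n\le30N$. By \eqref{lei} and Lemma \ref{lem-flux}(b), for $t\in[t_1,t_1+\tau]$,
\begin{equation}\label{exloc}
\int_J\eta^n(t)\,dx+\int_{t_1}^t\!\int_J\frac{(u_x^n)^2}{v^n}\,dx\,dt'\le3N|J|+B+C(N).
\end{equation}
Hence $\int_J\omega^n\le4N|J|+2B+C(N)\le10N|J|$ if $R_*$ is large. Downward induction proves the claim, and with it \eqref{exloc} for $|J|=R_*$.

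By \eqref{exloc} and \eqref{holder}, the fluxes through all cells are now bounded uniformly in $n$. So \eqref{lei} gives \eqref{avg} at time $t_1+\tau$, with a larger $B$ and the same $N$. Since $\tau$ depends only on $N$, we can iterate. Thus \eqref{class} holds uniformly in $n$ for every $T$.

\emph{Step 2. The limit.} By \eqref{holder} and $\Theta^n_x=u_0^n-u^n$, a subsequence of $\Theta^n$ converges locally uniformly to some $\Theta$. By \eqref{rep}, $v^n\to v$ in $C([0,T];L^1_\loc)$, where $v$ satisfies \eqref{rep}. Also $u^n(t)\rightharpoonup u(t):=u_0-\Theta_x(t)$ in $L^2_\loc$ for each $t$. Since $v^n$ is bounded below by a multiple of $t^{1/\gamma}$ on $[0,T]$, we may pass to the limit in
\[
v_t=u_x,\qquad u_t+p(v)_x=(\ln v)_{tx}.
\]
The dissipation equals $4|(\sqrt{v^n})_t|^2$. Lower semicontinuity therefore gives \eqref{class}, $u_x\in L^1_\loc$ and $(\ln v)_t=u_x/v$. It also gives $p(v)\in L^1_\loc$, by \eqref{holder}.

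It remains to check the initial value of $u$. For a test function $\varphi\ge0$, the energy identity of $(v^n,u^n)$ and \eqref{holder} give
\[
\int\varphi\eta(t)\,dx\le\int\varphi\eta(0)\,dx+O(t^{2\alpha}).
\]
By \eqref{rep}, $Q(v(t)|v_+)\to Q(v_0|v_+)$ in $L^1_\loc$ as $t\to0$. So the weak convergence $u(t)\rightharpoonup u_0$ is strong.
\end{proof}

\subsection{Relative entropy method}
Define
\[
G(w)=\frac\gamma{\gamma-1}\big(w^{2-1/\gamma}-w\big)-(w-1).
\]
Then $G(1)=G'(1)=0$ and $G''>0$. Hence $G(w)\ge c\min\{1,|w-1|^2\}$ and $w\le C(1+G(w))$. By \eqref{pieq}, $w_x=\gamma w(q-b)$. We introduce the nonnegative densities
\begin{align*}
d_1&=\gamma w(q-b)^2=\frac4\gamma\,|(\sqrt w)_x|^2,\\
d_2&=sa_xw\Big[\frac12\Big(h-\frac rs\Big)^2+\frac{\pi(v-\tv)}{\gamma-1}\Big]+sW_xG(w),\\
d_3&=\frac\gamma{\gamma-1}\,wv(\pi-p(v)).
\end{align*}

\begin{lemma}\label{lem-id}
Let $W$ be Lipschitz and independent of time, and put $j=(w-1)(u-k+sW)$. Then
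\begin{equation}\label{id}
(a\mathsf e)_t+j_x=-(d_1+d_2+d_3)+w_x(q-g)+swa_x\Gamma .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Gamma}, \eqref{Et} and \eqref{pieq},
\[
(a\mathsf e)_t=-a\pi_x(h-r/s)-(w-1)u_x-d_3 .
\]
The definition of $g$ gives
\begin{equation}\label{usplit}
u-k+sW=(h-r/s)+b-g .
\end{equation}
Thus $j_x=w_x(h-r/s+b-g)+(w-1)(u_x+sW_x)$, and
\[
(a\mathsf e)_t+j_x=w_x(b-g)+\pi a_x(h-r/s)+s(w-1)W_x-d_3 .
\]
The first term on the right equals $w_x(q-g)-d_1$. Next,
\begin{equation}\label{Gsplit}
\Gamma=\frac12\Big(h-\frac rs\Big)^2+\frac rs\Big(h-\frac rs\Big)+\frac{\pi(v-\tv)}{\gamma-1}+Q(W)\big(w^{1-1/\gamma}-1\big).
\end{equation}
Multiply this by $swa_x$, and use $wr=\pi$ and $a_xQ(W)=\frac\gamma{\gamma-1}W_x$. We obtain
\[
swa_x\Gamma=d_2+\pi a_x(h-r/s)+s(w-1)W_x,
\]
which proves \eqref{id}.
\end{proof}

In the windows $W$ equals $v_-$ or $v_+$. So the quantity
\[
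\cB(t)=\sum_{i=1}^3(1+M_i)\int_{I_i}|\chi_x|\,\mathsf e\,dx
\]
does not depend on the choice of minimizer. Below, $q(-R)$ and $q(Y_2)$ denote limits from inside $[-R,Y_2]$.

\begin{lemma}\label{lem-diff}
If $K$ is large enough and $(R,\ell)$ is admissible, then $\cJ$ is absolutely continuous on $[t_0,T]$. There is a measurable function $\cD(t)$ such that, almost everywhere,
\begin{equation}\label{diff}
\dot\cJ+\cD+\cB\le C\ell^{-2}\sum_{i=1}^3(1+M_i),
\end{equation}
and such that every minimizer satisfies
\begin{equation}\label{cD}
\int_\R\chi(d_1+d_2+d_3)\,dx+q(Y_2)\le\cD(t).
\end{equation}
\end{lemma}

\begin{proof}
Let $W$ be a minimizer at time $t$. Let $W^{t'}$ be obtained from it by stretching $[-R,Y_2(t)]$ affinely onto $[-R,Y_2(t')]$. By Lemma \ref{lem-min} and \eqref{Gamma}, the function $t'\mapsto\cF(t',W^{t'})$ is absolutely continuous. Its derivative is bounded by a multiple, independent of $t$ and $W$, of the integrable function $1+\|(\cE_t,h_t,v_t)(t')\|_{L^1(-3R,3R)}$. It lies above $\cJ$ and agrees with it at $t'=t$. Hence $\cJ$ is absolutely continuous.

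Now let $t$ be a point of differentiability of $\cJ$ and a Lebesgue point of $(\cE_t,h_t,v_t)$, viewed as an $L^1(-3R,3R)$-valued function. Then both functions are differentiable at $t$, and their derivatives agree.

We first compute the effect of the stretching. Its velocity field is $\lambda(x)=\dot Y_2(x+R)/(Y_2+R)$. Stretching by a factor $\theta$ turns $\int H(q,g)$ into $\int\theta H(q/\theta,g)$, whose derivative at $\theta=1$ is $\int(g-q)$. So by \eqref{EL} the stretching contributes
\[
-\int_{-R}^{Y_2}\Big(\lambda a_x\Gamma+\frac{\lambda_x}s(q-g)\Big)dx=-\frac{\dot Y_2}s\,q(Y_2).
\]
For the rest of the derivative we use \eqref{id}. By \eqref{EL}, its last two terms equal $(w(q-g))_x$ on $[-R,Y_2]$, where $\chi=1$. They vanish elsewhere. Thus
\[
\dot\cJ=-\int\chi(d_1+d_2+d_3)\,dx+\Big(w(Y_2)-\frac{\dot Y_2}s\Big)q(Y_2)-w(-R)q(-R)+\int(\chi_ta\mathsf e+\chi_xj)\,dx .
\]
If $K\ge s\max\{1,v_+^\gamma\}$, the coefficient of $q(Y_2)$ is at most $-1$.

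In a window $q=g=0$ and $b=-w_x/(\gamma w)$. Hence $j=(w-1)(h-r/s)-\gamma^{-1}(w-1-\ln w)_x$ there. By \eqref{ecoer} and $|w-1|\le(1+w)|\ln w|$, we have on $I_i$
\[
|(w-1)(h-r/s)|\le C(1+M_i)\mathsf e,\qquad |w-1-\ln w|\le C(1+M_i)\mathsf e^{1/2}.
\]
The choice of $\zeta$ gives $|\chi_{xx}|\mathsf e^{1/2}\le|\chi_x|\mathsf e+C\ell^{-3}$. After an integration by parts, \eqref{chi} yields
\[
\int_{I_i}(\chi_ta\mathsf e+\chi_xj)\,dx\le(1+M_i)\Big[(C-Kv_-^\gamma)\int_{I_i}|\chi_x|\mathsf e\,dx+C\ell^{-2}\Big].
\]
Fix $K$ so that also $Kv_-^\gamma\ge C+1$. Define $\cD$ by equality in \eqref{diff}, and put $\cD=\infty$ on the exceptional null set. Then \eqref{cD} holds.
\end{proof}

The next lemma says that the solution is close to a shock profile whenever $\cD$ is small. It requires no bound on $\cJ$.

\begin{lemma}\label{lem-coer}
Fix a weak solution. Let $t_n$ be times with $\cD(t_n)\to0$, where the admissible parameters $t_0,T,R,\ell$ may depend on $n$. Put $z_n=z(t_n)$. Then, at the times $t_n$,
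\begin{equation}\label{Wconv}
\|q-g\|_{L^\infty(\R)}+\|W-V(\cdot-z_n)\|_{L^\infty(\R)}\to0 .
\end{equation}
If $L\ge1$ and $\int_{|x-z_n|\le L}u_x^2/v\,dx$ stays bounded, then also
\begin{equation}\label{locconv}
\Big\||u-U(\cdot-z_n)|+\frac{|v-V(\cdot-z_n)|}{1+v_0}\Big\|_{L^\infty(|x-z_n|\le L)}\to0 .
\end{equation}
Finally, every minimizer at every time satisfies $q\le C$ for $x\le Y_2-1$.
\end{lemma}

\begin{proof}
By \eqref{Gsplit}, the negative part of $\Gamma$ satisfies $\Gamma_-\le C\min\{1,|h-r/s|+|w-1|\}$. Treating $w<1/2$ and $w\ge1/2$ separately, we get $a_x\Gamma_-^2\le Cd_2$. Therefore
\[
m:=s\int a_x\Gamma_-\,dx\le C\min\{1,\cD^{1/2}\}.
\]
By \eqref{EL}, $(q-g)(x)\le(q-g)(x')+m$ whenever $-R\le x\le x'\le Y_2$. Averaging over $x'\in[x,x+1]$ proves the last claim. Comparing with the endpoints, where $g=0$, gives $-m\le q-g\le q(Y_2)+m$. Hence
\[
\|q-g\|_{L^\infty(\R)}\le C(\cD^{1/2}+\cD).
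\]
So $W_x=Wg(W)+o(1)$ and $W(z_n)=V(0)$. By \eqref{profile} and Gronwall's inequality, $W(\cdot+z_n)\to V$ locally uniformly. Monotonicity makes this convergence uniform on $\R$, which proves \eqref{Wconv}.

On $J_n=[z_n-L,z_n+L]$ we now have $W_x\ge c(L)>0$ for large $n$. In particular $\chi=1$ there, and \eqref{cD} gives
\[
\int_{J_n}\big(G(w)+|(\sqrt w)_x|^2\big)\,dx\to0 .
\]
Thus $w\to1$ and $\tv-V(\cdot-z_n)\to0$ uniformly on $J_n$. Using \eqref{cD} again, $h-r/s$ and $b-q$ tend to zero in $L^2(J_n)$, and $v-\tv$ tends to zero in $L^1(J_n)$. By \eqref{usplit}, $u-U(\cdot-z_n)\to0$ in $L^2(J_n)$. This convergence is uniform, because for $x<x'$ in $J_n$
\begin{equation}\label{equi}
|u(x')-u(x)|^2\le\int_x^{x'}v\,\int_x^{x'}\frac{u_x^2}v,\qquad \int_x^{x'}v\le C|x'-x|+o(1).
\end{equation}

Finally, $(v_0e^{-\Theta})^\gamma=v^\gamma-\tv^\gamma\to0$ in measure on $J_n$. By \eqref{uloc}, $v_0$ has a fixed positive lower bound on at least half of each cell. The oscillation of $\Theta$ on $J_n$ is bounded, since $\Theta_x=u_0-u$. Hence $\min_{J_n}\Theta\to\infty$, and \eqref{major} completes the proof of \eqref{locconv}.
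\end{proof}

\subsection{Estimates for data of infinite energy}

\begin{proposition}\label{prop-sub}
There are constants $\ell_0,C_0\ge1$, depending only on $\gamma$ and the end states, with the following property. Let $(v,u)$ be a weak solution whose data satisfy \eqref{sub}, and let $\ell\ge\ell_0$. Then there exist $t_0$ and $R_0$ such that, whenever $T>t_0$ and $R\ge\max\{R_0,C_0T\}$, the pair $(R,\ell)$ is admissible on $[t_0,T]$ and
\begin{align}
\sup_{[t_0,T]}\cJ+\int_{t_0}^T(\cD+\cB)\,dt&\le CR/\ell^2,\label{sub1}\\
\int_{t_0}^T\!\!\int_{-R}^R\frac{u_x^2}v\,dx\,dt&\le CR,\label{sub2}\\
|z(t)-s(t-t_0)|+\int_{-R}^R|v-S_{z(t)}|\,dx&\le CR/\ell\qquad(t_0\le t\le T).\label{sub3}
\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1. Choice of $t_0$ and $R_0$.} Let $W_0$ equal $v_-$ for $x\le0$ and $v_+$ for $x\ge1$, with $\ln W_0$ affine on $[0,1]$. Its penalty $\int H(q,g)$ is finite. Fix $t_0\ge1$, and form $\omega$ on $[0,t_0]$ with the state $(v_\pm,u_\pm)$ for $\pm x>0$. The fluxes are bounded, so \eqref{lei} and \eqref{sub} give
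\[
\sup_{t\le t_0}\int_{-R}^R\eta_*\,dx+\int_{-R}^R\omega\,dx=o(R).
\]
Since $\Theta$ is bounded on $[0,t_0]\times\R$, \eqref{pi} then gives $\int_{-R}^R|h(t_0)-u_\pm|^2dx=o(R)$.

It remains to estimate the last term in the first line of \eqref{e}. By Lemma \ref{lem-flux}(a) there is $\omega_0>0$, depending on $t_0$, such that $v_0\le2v_+$ and $\sup_{t\le t_0}|\Theta-p_\pm t|\le1$ wherever $\omega\le\omega_0$. At these points $\pi(t_0)\le C$, and \eqref{major} gives $v(\pi-p(v))\le Ce^{-p_+t_0}$ at time $t_0$. At the other points, \eqref{major} bounds $v(\pi-p(v))$ by a multiple of $v_0$, hence by a multiple of $\omega$. Consequently
\[
\limsup_{R\to\infty}\frac1R\int_{-3R}^{3R}\mathsf e(W_0)(t_0)\,dx\le Ce^{-p_+t_0}.
\]
We can therefore choose $t_0$, and then $R_0\ge8\ell^2$, so that for all $R\ge R_0$
\begin{equation}\label{init}
\int_{-3R}^{3R}\mathsf e(W_0)(t_0)\,dx\le\frac R{\ell^2},\qquad \int_{-3R}^{3R}u(t_0)^2\,dx\le CR .
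\end{equation}
In particular $\cJ(t_0)\le CR/\ell^2$. By \eqref{diff} and \eqref{adm}, estimate \eqref{sub1} holds on every interval $[t_0,T']$ on which $(R,\ell)$ is admissible.

\emph{Step 2. Admissibility.} Fix $T$. Since $\pi$ is bounded on $[t_0,T]\times\R$, the pair $(R,\ell)$ is admissible for all sufficiently large $R$. So it suffices to show that admissibility of $(3R,\ell)$ implies that of $(R,\ell)$ when $R\ge\max\{R_0,C_0T\}$. Quantities belonging to $(3R,\ell)$ carry a hat.

Suppose that $\Sigma(T')=R/(4K)$ for some $T'\le T$. Up to time $T'$ the windows $I_i$ lie in the region where $\hat\chi\ge1$. Put $\theta=(v_-/v_+)^\gamma/4$. At each time and for each $i$ there are two cases.

If $\min_{I_i}\pi<\theta M_i$, then $\max_{I_i}\hat w\ge v_-^\gamma M_i$ and $\min_{I_i}\hat w\le v_-^\gamma M_i/4$. Hence
\[
M_i\le C\ell\int_{I_i}|(\sqrt{\hat w})_x|^2\,dx\le C\ell\hat\cD .
\]
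If $\min_{I_i}\pi\ge\theta M_i$, then by \eqref{ecoer} either $M_i\le C$ or $\mathsf e\ge1$ on $I_i$. In the latter event $M_i\le\cB$.

In all cases $M_i\le C+\cB+C\ell\hat\cD$. Applying \eqref{sub1} at both scales, we obtain
\[
\Sigma(T')\le CT+CR/\ell<R/(4K),
\]
provided $C_0$ and $\ell_0$ are large. This contradiction proves admissibility, and hence \eqref{sub1}.

\emph{Step 3. Proof of \eqref{sub2}.} Lemma \ref{lem-chain} and \eqref{pieq} give
\[
\Big(\frac{u^2-h^2}2\Big)_t+\big((\sigma-\pi)u\big)_x=(\sigma-\pi)u_x+\gamma\pi b^2 .
\]
Here $\sigma-\pi=-u_x/v-(\pi-p(v))$ and $v(\pi-p(v))^2\le C\hat d_3$. Therefore
\[
(\sigma-\pi)u_x\le-\frac{u_x^2}{2v}+C\hat d_3,\qquad v(\sigma-\pi)^2\le\frac{2u_x^2}v+C\hat d_3 .
\]
On the support of $\chi$ we have $\hat\chi\ge1$, and $\hat q\le C$ by Lemma \ref{lem-coer}. So on this set
\[
\pi b^2\le C(\hat d_1+\hat w\hat q^2)\le C(\hat d_1+\hat d_2+\hat W_x).
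\]
In $I_i$ we have $1/v\le\pi^{1/\gamma}\le1+M_i$. By Young's inequality and \eqref{chi},
\[
\chi_x(\sigma-\pi)u+\chi_t\frac{u^2-h^2}2\le\frac C\ell\,v(\sigma-\pi)^2+C(1+M_i)|\chi_x|(1+\mathsf e).
\]
Now test the identity with $\chi$. Use \eqref{adm}, \eqref{sub1}, \eqref{init} and the bound $\int\chi h^2\le C(R+\cJ)$. If $P(R)$ denotes the left side of \eqref{sub2}, we get
\[
P(R)\le CR+C\ell^{-1}P(3R).
\]
By \eqref{class}, $P(R)/R$ is bounded for fixed $T$. Divide by $R$ and take the supremum over $R\ge\max\{R_0,C_0T\}$. The last term is absorbed if $\ell_0$ is large, and \eqref{sub2} follows.

\emph{Step 4. Proof of \eqref{sub3}.} By \eqref{ecoer}, \eqref{tight}, \eqref{sub1} and \eqref{init},
\[
\int_{|x|\le3R/2}\big(|v(t)-S_{z(t)}|+|v(t_0)-S_0|\big)\,dx\le CR/\ell .
\]
Take $0\le\varphi\le1$ equal to one on $[-5R/4,5R/4]$ and supported in $[-3R/2,3R/2]$, with $R|\varphi'|+R^2|\varphi''|\le C$. On the support of $\varphi'$ we have $W=v_\pm$ and $r/s=u_\pm$. Since $u=h+(\ln\tv)_x$, \eqref{ecoer} and \eqref{sub1} give
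\[
\frac d{dt}\int\varphi v\,dx=u_+-u_--\int\varphi'(h-u_\pm)\,dx+\int\varphi''\ln\frac{\tv}{v_\pm}\,dx=u_+-u_-+O(\ell^{-1}).
\]
Integrate in time, and use \eqref{rh} and $\int\varphi(S_z-S_0)\,dx=-(v_+-v_-)z$. This proves \eqref{sub3}.
\end{proof}

\subsection{Estimates for data of finite energy}
We begin with a bound which grows in time.

\begin{lemma}\label{lem-crude}
If $E_0=\int_\R\eta_0\,dx<\infty$, then
\[
\int_0^TD\,dt\le C(E_0+T)\quad\text{for }T\ge1,\qquad \sup_{t\le3}E(t,0)\le C(E_0).
\]
\end{lemma}

\begin{proof}
The fluxes are bounded, so \eqref{lei} shows that $\sup_{t\le T}E(t,0)+\int_0^TD\,dt$ is finite. By Lemma \ref{lem-flux}(a), the fluxes through distant cells then tend to zero.

Let $y(t,x)$ be the Eulerian position, defined by $y_x=v$, $y_t=u$ and $y(0,0)=0$. By \eqref{class} and Jensen's inequality, the integrals of $v$ over cells are bounded below. So $y\to\pm\infty$ as $x\to\pm\infty$, uniformly for $t\le T$. Let $\bar v$ and $\bar u$ be smooth monotone functions of $y$, equal to $v_\pm$ and $u_\pm$ for $\pm y\ge T$, with derivatives $O(1/T)$. Put $\bar p=p(\bar v)$ and $\bar\eta=\eta(v,u|\bar v,\bar u)$. Lemma \ref{lem-chain} and \eqref{elem} give
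\begin{align*}
\bar\eta_t+\big((\sigma-\bar p)(u-\bar u)\big)_x+\frac{u_x^2}v
&=\bar u'\big(u_x-u(u-\bar u)-v(p(v)-\bar p)\big)+\bar p'(\bar uv-u\bar v)\\
&\le\frac{u_x^2}{2v}+\frac CT(\bar\eta+v)\mathbf 1_{\{|y|\le T\}} .
\end{align*}
We have $\int_{|y|\le T}v\,dx=2T$. By \eqref{elem} this also gives $\int\bar\eta(0)\,dx\le C(E_0+T)$. Gronwall's inequality yields
\[
\sup_{t\le T}\int_\R\bar\eta\,dx+\int_0^TD\,dt\le C(E_0+T).
\]

Now take $T=3$. The energies on cells are at most $C(E_0)$, so $|u(t,0)|\le C(E_0)(1+D^{1/2})$. Hence $|y(t,0)|\le B$ for some $B=C(E_0)$. Where $|y|>B+3$ we have $\eta_*=\bar\eta$, and elsewhere $\eta_*\le C(\bar\eta+v)$. Integration gives the second bound.
\end{proof}

In the next proposition and in Section \ref{sec-fin}, constants may depend on the solution, but not on time. Put $T_n=2^n$, $\ell_n=T_n$ and $R_n=T_n^6$.

\begin{proposition}\label{prop-fin}
Let $\int_\R\eta_0\,dx<\infty$. There is $n_0$ such that $(R_n,\ell_n)$ is admissible on $[T_n,T_{n+1}]$ for all $n\ge n_0$. If $\cJ$ and $\cD$ are defined with these parameters on $[T_n,T_{n+1})$, then
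\begin{equation}\label{fin1}
\sup_{t\ge T_{n_0}}\cJ(t)+\int_{T_{n_0}}^\infty\cD\,dt<\infty .
\end{equation}
Moreover, as $n\to\infty$,
\begin{equation}\label{fin2}
\sup_{T_n\le t\le T_{n+1}}\Big(\int_{|x|\ge R_n}\eta_*\,dx+\sup_{\pm x\ge R_n}|\pi-p_\pm|\Big)\to0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $A_n=\{R_{n-1}\le|x|\le3R_n\}$, and form $\omega$ on $[0,T_{n+1}]$ with the state $(v_\pm,u_\pm)$ for $\pm x>0$. Lemma \ref{lem-crude} gives $\int_\R\omega\le CT_n$. So each of the four intervals $\pm[R_{n-1}/2,R_{n-1}]$ and $\pm[3R_n,4R_n]$ contains a cell $I$ with $\int_I\omega\le CT_n^{-5}$. For large $n$, Lemma \ref{lem-flux}(a) gives $\Phi(I)\le CT_n^{-2}$. By \eqref{lei},
\[
\epsilon_n:=\sup_{t\le T_{n+1}}\int_{A_n}\eta_*\,dx+\int_0^{T_{n+1}}\!\!\!\int_{A_n}\frac{u_x^2}v\,dx\,dt
\le2\int_{R_{n-1}/2\le|x|\le4R_n}\eta_0\,dx+CT_n^{-2}.
\]
Each point belongs to at most two of the sets on the right, so $\sum\epsilon_n<\infty$.

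Let $\delta_n=\sum_{i\ge n}\epsilon_i$. It bounds the energy and the dissipation in $[0,T_{n+1}]\times\{|x|\ge R_{n-1}\}$. On each cell and each unit time interval in this region, apply Lemma \ref{lem-flux}(a) at one suitable point, and then use $\Theta_x=u_0-u$. Summing over the time intervals gives, for large $n$,
\[
|\Theta(t,x)-\Theta(\tau,x)-p_\pm(t-\tau)|\le C\delta_n^{1/2}(1+t-\tau)\qquad(0\le\tau\le t\le T_{n+1},\ \pm x\ge R_{n-1}).
\]
Together with \eqref{pi}, this shows that $\pi\to p_\pm$ uniformly on $[T_n,T_{n+1}]\times\{\pm x\ge R_{n-1}\}$. So \eqref{fin2} holds. On the same set, \eqref{pi} and \eqref{major} also give
\[
|h-u_\pm|\le C\int_0^te^{-c(t-\tau)}|u(\tau)-u_\pm|\,d\tau,\qquad v(\pi-p(v))\le Cv_0e^{-ct}.
\]
By \eqref{e}, it follows that
\begin{equation}\label{annulus}
\int_{A_n}\mathsf e(v_\pm)(T_n)\,dx\le C\epsilon_n+CR_ne^{-cT_n}.
\end{equation}

While the windows stay in $A_n$ their speeds are bounded. They therefore travel a distance $O(T_n)$, and $(R_n,\ell_n)$ is admissible for large $n$. Denote the corresponding functional and cutoff by $\cJ_n$ and $\chi_n$. By \eqref{diff},
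\[
\sup_{[T_n,T_{n+1}]}\Big(\cJ_n(t)+\int_{T_n}^t\cD\,d\tau\Big)\le\cJ_n(T_n)+C/T_n .
\]
A minimizer for $\cJ_{n-1}(T_n)$ is a competitor for $\cJ_n(T_n)$. For $|x|\le3R_{n-1}/2$ we have $\chi_n=1\le\chi_{n-1}$. The rest of the support of $\chi_n$ lies in $A_n$, and there the competitor equals $v_\pm$. So by \eqref{annulus},
\[
\cJ_n(T_n)\le\cJ_{n-1}(T_n)+C\epsilon_n+CR_ne^{-cT_n}.
\]
All the errors are summable in $n$, which proves \eqref{fin1}.
\end{proof}

\section{The proof of Theorem \ref{main}}

Existence was proved in Proposition \ref{prop-ex}. Let $(v,u)$ be any weak solution.

\subsection{Finite energy}\label{sec-fin}
We use the construction of Proposition \ref{prop-fin}. By \eqref{fin1} there is a positive function $\epsilon(t)\downarrow0$ with $\int^\infty\cD/\epsilon\,dt<\infty$. Let $\fG=\{t\ge T_{n_0}:\cD(t)\le\epsilon(t)\}$. Its complement in $(0,\infty)$ has finite measure, and $\cD(t)\to0$ as $t\to\infty$ in $\fG$.

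\smallskip
\emph{Step 1. Times in $\fG$.} Let $t\in\fG\cap[T_n,T_{n+1})$ tend to infinity, and put $J=[-3R_n/2,3R_n/2]$. By \eqref{ecoer}, \eqref{cD} and \eqref{fin1},
\[
\int_J|\ln w|^2\,dx\le C,\qquad \int_J|(\sqrt w)_x|^2\,dx\to0 .
\]
Hence $w\to1$ uniformly on $J$. Indeed, by the second relation a fixed deviation from $1$ would persist on intervals of unbounded length, contradicting the first. Since $\tv=Ww^{-1/\gamma}$, \eqref{Wconv} and \eqref{fin2} give
\begin{equation}\label{vconv}
\|\tv(t)-V(\cdot-z(t))\|_{L^\infty(\R)}\to0 .
\end{equation}
The functions $h-r/s$ and $b-q$ are bounded in $L^2(J)$. So is $q-g$, by \eqref{tight} and the inequality $\int(q-g)^2\le\|q-g\|_{L^\infty}\int(q+g)$. By \eqref{usplit}, $u-k+sW$ is bounded in $L^2(J)$. Also $Q(v|S_z)\le C(Q(v|W)+|W-S_z|)$. With \eqref{tight} and \eqref{fin2}, we conclude that $E(t,z(t))\le C$ for large $t\in\fG$.

\smallskip
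\emph{Step 2. The specific volume at all times.} Apply Lemma \ref{lem-crude} with the origin moved to $(t,z(t))$. For large $t\in\fG$ it gives
\begin{equation}\label{unit}
\sup_{t\le t'\le t+3}E(t',z(t))+\int_t^{t+3}D\,dt'\le C .
\end{equation}
These intervals cover all large times. Thus \eqref{holder} holds with a single constant for all cells and all times.

For large $t\notin\fG$, redefine $z(t)=z(t^*)$, where $t^*\in\fG$, $t^*\le t$ and $t-t^*\to0$. For $t_1\le t$, \eqref{pi} gives
\begin{equation}\label{step}
\tv(t)^\gamma=e^{-\gamma(\Theta(t)-\Theta(t_1))}\,\tv(t_1)^\gamma+\gamma\int_{t_1}^te^{-\gamma(\Theta(t)-\Theta(\tau))}\,d\tau .
\end{equation}
Taking $t_1=t^*$ and using \eqref{holder}, we see that \eqref{vconv} holds as $t\to\infty$ without restriction. Likewise \eqref{unit} holds for all large $t$, with $2$ in place of $3$. Since $E(t,z)+E(t,z')\ge c|z-z'|$, it follows that
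\begin{equation}\label{zinc}
|z(t+\tau)-z(t)|\le C\qquad(0\le\tau\le1).
\end{equation}

By \eqref{vconv}, $c\le\pi\le C$ for $t\ge1$. By \eqref{pi}, $\partial_t\ln\int_0^te^{\gamma\Theta}d\tau=\gamma\pi$, and so $\Theta\ge ct-C$. Now \eqref{major} gives
\begin{equation}\label{rough}
0\le v-\tv\le Cv_0e^{-ct}.
\end{equation}
This proves \eqref{vbound} for $t\ge1$. For $t\le1$ it follows from \eqref{rep}.

\smallskip
\emph{Step 3. The velocity at times of bounded dissipation.} Let $t_n\in\fG$ tend to infinity with $D(t_n)$ bounded. We claim that
\[
\|u(t_n)-U(\cdot-z(t_n))\|_{L^\infty(\R)}\to0 .
\]
By Lemma \ref{lem-coer}, it suffices to show that $u(t_n,x_n)\to u_\pm$ whenever $x_n-z(t_n)\to\pm\infty$. Fix $\tau\in(0,1)$ and set
\[
f_n(x)=\frac1\tau\int_{t_n}^{t_n+\tau}u(t,x_n+x)\,dt-u_\pm .
\]
Then $\tau f_n'(x)=v(t_n+\tau,x_n+x)-v(t_n,x_n+x)$. This tends to zero in $L^1_\loc$ by \eqref{vconv}, \eqref{zinc} and \eqref{rough}. By \eqref{unit}, $\limsup_n\int_{-L}^Lf_n^2\,dx\le C$ for every $L$. Hence $f_n\to0$ locally uniformly.

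For $0<\rho\le1$ and $t_n\le t\le t_n+\tau$, the identity $\Theta_x=u_0-u$ and \eqref{holder} give
\[
\Big|\int_{x_n}^{x_n+\rho}(u(t)-u(t_n))\,dx\Big|\le C\tau^\alpha .
\]
As $\tau$ is arbitrary, $\int_{x_n}^{x_n+\rho}(u(t_n)-u_\pm)\,dx\to0$. As in \eqref{equi}, the oscillation of $u(t_n)$ on $[x_n,x_n+\rho]$ is $O(\rho^{1/2})+o(1)$. Letting $\rho\to0$ proves the claim.

\smallskip
\emph{Step 4. The velocity at all times.} Fix $\kappa_0,\tau\in(0,1)$. For large $t$, \eqref{unit} gives a time $t_1\in\fG\cap[t-\tau,t]$ with $D(t_1)\le C/\tau$. Put $f=u-U(\cdot-z(t_1))$. By Step 3, $|f(t_1)|\le\kappa_0$ if $t$ is large. For $\kappa\ge\kappa_0$ let
\[
f_\kappa=(f-\kappa)_+,\qquad m(\kappa)=\big|\{f>\kappa\}\cap([t_1,t]\times\R)\big| .
\]
Since $v\ge c$,
\[
\sigma f_x=\Big(p(v)-\frac{U'}v\Big)f_x-\frac{f_x^2}v\le C-\frac{f_x^2}{2v}.
\]
We integrate \eqref{chain} over $\R$. There is no contribution from infinity, by \eqref{holder} and \eqref{unit}. The result is
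\[
\sup_{[t_1,t]}\|f_\kappa\|_{L^2}^2+\int_{t_1}^t\!\!\int_\R\frac{|\partial_xf_\kappa|^2}v\,dx\,dt'\le Cm(\kappa).
\]
The integrals of $v$ over cells are bounded, so $\|f_\kappa\|_{L^\infty}^2\le C\int(f_\kappa^2+|\partial_xf_\kappa|^2/v)\,dx$. Hence $\iint f_\kappa^4\le Cm(\kappa)^2$, and
\[
m(\kappa')\le C(\kappa'-\kappa)^{-4}m(\kappa)^2\qquad(\kappa'>\kappa\ge\kappa_0).
\]
Stampacchia's lemma \cite[Lemme 4.1]{St} states that a nonnegative nonincreasing function with this property vanishes at $\kappa_0+4(Cm(\kappa_0))^{1/4}$. By \eqref{unit}, $m(\kappa_0)\le C\tau/\kappa_0^2$. The same argument applies to $-f$, so
\[
\|f(t)\|_{L^\infty}\le\kappa_0+C(\tau/\kappa_0^2)^{1/4}.
\]
By \eqref{step} and \eqref{holder}, $\|\tv(t)-\tv(t_1)\|_{L^\infty}\le C\tau^\alpha$. With \eqref{vconv} and $U=k-sV$, this gives
\[
\|U(\cdot-z(t))-U(\cdot-z(t_1))\|_{L^\infty}\le C\tau^\alpha+o(1).
\]
Let $t\to\infty$, then $\tau\to0$, and then $\kappa_0\to0$. We obtain
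\begin{equation}\label{uconv}
\|u(t)-U(\cdot-z(t))\|_{L^\infty(\R)}\to0 .
\end{equation}

\smallskip
\emph{Step 5. The shift.} Integrate $v_t=u_x$ over $[t,t+\tau]\times[z(t)-L,z(t)+L]$. By \eqref{vconv}, \eqref{zinc}, \eqref{rough} and \eqref{uconv},
\[
-(v_+-v_-)\big(z(t+\tau)-z(t)\big)=(u_+-u_-)\tau+O(e^{-cL})+o(1),
\]
uniformly for $\tau\in[0,1]$. So $z(t+\tau)-z(t)-s\tau\to0$ uniformly in $\tau$.

Let $X$ be constant up to some large integer time, and afterwards piecewise affine with $X(n)=z(n)-sn$ at the integers. Then $\dot X(t)\to0$ and $z(t)-st-X(t)\to0$. Now \eqref{conv1} follows from \eqref{vconv}, \eqref{rough}, \eqref{uconv} and \eqref{unit}, together with Lemma \ref{lem-crude} on bounded time intervals. This proves part (i).

\subsection{Infinite energy}
For an integer $m\ge1$, let $\fG_m$ be the set of times $t$ for which there is a rational number $z$ with
\[
|z-st|<\frac tm,\qquad
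\Big\||u(t)-U(\cdot-z)|+\frac{|v(t)-V(\cdot-z)|}{1+v_0}\Big\|_{L^\infty(|x-z|\le m)}<\frac1m .
\]
These sets are measurable and decrease with $m$. We show that each has density one.

Fix $m$ and $\Lambda>0$. By Lemma \ref{lem-coer} there is $\delta>0$, independent of the admissible parameters, with the following property. If
\begin{equation}\label{good}
\cD(t)\le\delta,\qquad \int_{|x-z(t)|\le m+1}\frac{u_x^2}v\,dx\le\Lambda,
\end{equation}
then the second condition defining $\fG_m$ holds for all $z$ sufficiently close to $z(t)$.

Take $\ell\ge\ell_0$, and apply Proposition \ref{prop-sub} with $T$ large and $R=C_0T$. By \eqref{sub1}, and by \eqref{sub2} at scale $3R$, the set of $t\in[t_0,T]$ where \eqref{good} fails has measure at most $CT/(\delta\ell^2)+CT/\Lambda$. By \eqref{sub3}, $|z(t)-st|<t/m$ as soon as $t>m(st_0+CT/\ell)$. Therefore
\[
\limsup_{T\to\infty}\frac{|[0,T]\setminus\fG_m|}T\le\frac C{\delta\ell^2}+\frac{Cm}\ell+\frac C\Lambda .
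\]
Let $\ell\to\infty$ and then $\Lambda\to\infty$. This shows that $\fG_m$ has density one.

Choose $\tau_m\uparrow\infty$ such that $|[0,T]\setminus\fG_m|\le T/m$ for $T\ge\tau_m$, and set
\[
\fG=\bigcup_{m\ge1}\fG_m\cap[\tau_m,\tau_{m+1}).
\]
For $T\in[\tau_m,\tau_{m+1})$ the set $\fG$ contains $\fG_m\cap[\tau_1,T]$. Hence $\fG$ has density one. For $t\in\fG_m\cap[\tau_m,\tau_{m+1})$ put $X(t)=z-st$, where $z$ is the first rational, in a fixed enumeration, satisfying the two conditions above. Put $X=0$ elsewhere. Then $X$ is measurable, $X(t)=o(t)$, and \eqref{conv2} holds.

Finally, apply \eqref{sub3} with $t=T$ and $R=\max\{C_0,L\}T$. Since $V-S_0$ is integrable, the upper limit in \eqref{conv3} is at most $C\max\{C_0,L\}/\ell$. Letting $\ell\to\infty$ proves \eqref{conv3} and completes the proof of Theorem \ref{main}. \qed

\end{document}
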